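\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}[1]{{\mathcal #1}}
\allowdisplaybreaks

\title[Non-reversible walks with long jumps]{Non-reversible random walks with long jumps in ergodic environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{random walk in random environment; long jumps; stochastic homogenization; invariant measure; invariance principle}

\begin{document}

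\begin{abstract}
We prove a quenched stable invariance principle for non-reversible random walks with long jumps of index $\alpha<1$, whose rates depend on a stationary ergodic environment at both ends of the jump, and we find the sharp logarithmic modulus of continuity for this dependence.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a random walk in a random environment is whether ergodicity of the environment is enough for a scaling limit. Positive answers were given by Kipnis and Varadhan \cite{KV} for reversible walks, by Kozma and T\'oth \cite{KT} for doubly stochastic walks under an $H_{-1}$ condition, and by Papanicolaou and Varadhan \cite{PV} and Lawler \cite{Law} in the balanced case. In each of these situations, the \emph{environment seen from the walker} has an invariant measure which is absolutely continuous with respect to the law of the environment. Without such structure, the existence of this measure is the main obstacle.

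This article is about walks that jump from $x$ to $y$ at a rate comparable to $|x-y|^{-d-\alpha}$. In the reversible case, stable limits were obtained by Chen, Kumagai and Wang \cite{CKW} for independent conductances and by Chen, Chen, Kumagai and Wang \cite{CCKWa} in ergodic media. Kassmann, Piatnitski and Zhizhina \cite{KPZ} studied operators on $\R^d$ whose kernel depends on the medium at both $x$ and $y$. For $\alpha<1$ they homogenized non-symmetric kernels in periodic media. In random media they treated only reversible kernels, and the non-reversible ergodic case was left open.

The results we know for non-reversible random media need either independence or a special form of the kernel. Chen, Chen, Kumagai and Wang \cite{CCKWb} assumed independent rates. Schwab \cite{Sch} and Klimsiak, Komorowski and Marino \cite{KKM} allowed ergodic media, but their kernels are even and homogeneous in $y-x$, so the point of arrival is not seen. These two works rely on the Aleksandrov--Bakelman--Pucci estimate of Guillen and Schwab \cite{GS}. Related occupation estimates were recently found for kinetic jump processes \cite{Kin}. For general kernels comparable to the stable one, Jiang and Xu \cite{JX} showed that the integral Aleksandrov--Bakelman--Pucci estimate is false.

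We consider the rates $\Lambda(\sigma_x,\sigma_y)|x-y|_2^{-d-\alpha}$, where $0<\alpha<1$, the field $\sigma$ is stationary and ergodic, and $\Lambda$ is a positive function with modulus of continuity $|\log\varepsilon|^{-\theta}$. We assume no symmetry, no mixing and no smallness of the disorder. For $\theta>1/2$ we construct an invariant measure of finite relative entropy (Theorem \ref{thm:measure}) and prove a quenched invariance principle (Theorem \ref{thm:ip}), in every dimension. For $\theta=1/2$ both conclusions can fail (Theorem \ref{thm:counter}). The invariance principle also holds on $\R^d$ with H\"older coefficients (Theorem \ref{thm:cont}).

The proof compares the invariant density of a periodized walk with the uniform density, one dyadic scale at a time. Its relative change at a given scale is controlled by two families of local statistics of $\sigma$. Those taken at the points of departure form a martingale under the invariant measure. Those taken at the points of arrival form a martingale under the uniform measure. The difficulty is that the two quadratic variations are bounded under different measures, and we resolve it by factorizing the density. Freezing the coefficients in an adjoint equation to obtain absolute continuity is an idea found in the work of De Philippis and Rindler \cite{DR}. The passage from Carleson bounds to integrability of a density, and the use of lacunary cosines to destroy it, go back to Fefferman, Kenig and Pipher \cite{FKP}. Once the invariant measure is available, we identify the limit by exponential martingales, as Jara \cite{Jara} and Zhao \cite{Zhao} did for tagged particles in exclusion processes.

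The restriction $\alpha<1$ makes the drift produced by short jumps a lower order term. We prove nothing for $\alpha\geq1$.

The model and the theorems are stated in Section \ref{sec:results}. Section \ref{sec:measure} constructs the invariant measure. Sections \ref{sec:ip} and \ref{sec:tight} give convergence of the finite dimensional laws and tightness. Section \ref{sec:counter} contains the counterexample, and Section \ref{sec:cont} treats continuous space. Two lemmas on martingales are proved in the appendix.

\section{Notation and Results}\label{sec:results}

Fix $d,q\geq1$ and $0<\alpha<1$. We write $|\cdot|$ for the maximum norm and $|\cdot|_2$ for the Euclidean norm. Distances are measured in the former. Put $p(z)=|z|_2^{-d-\alpha}$ for $z\neq0$, and $p(0)=0$.

Let $E=[0,1]^q$, and let $\Lambda:E\times E\to\R$ satisfy, for some $\lambda,K,\theta>0$,
\begin{equation}\label{ass}
\lambda\leq\Lambda\leq K,\qquad |\Lambda(s,t)-\Lambda(s',t')|\leq K\big(\log (e^2/\varepsilon)\big)^{-\theta}\quad\text{if } |s-s'|,|t-t'|\leq\varepsilon\leq1 .
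\end{equation}
An \emph{environment} is an element $\sigma$ of $\Omega=E^{\Z^d}$. The shifts are $(\tau_x\sigma)_y=\sigma_{x+y}$. Let $\P$ be a probability measure on $\Omega$ which is invariant and ergodic under the shifts. We denote its expectation by $\E$, and the law of $\sigma_0$ by $\nu$.

Given $\sigma$, let $\{X_t\}_{t\geq0}$ be the Markov chain on $\Z^d$ with $X_0=0$ and generator
\[
L^\sigma\varphi(x)=\sum_{y\in\Z^d}\Lambda(\sigma_x,\sigma_y)\,p(y-x)\,[\varphi(y)-\varphi(x)].
\]
Its law and expectation are $\mathbf P_\sigma$ and $\mathbf E_\sigma$. The \emph{environment process} $\sigma(t)=\tau_{X_t}\sigma$ has the bounded generator
\[
\mc Lf(\sigma)=\sum_{z\in\Z^d}\Lambda(\sigma_0,\sigma_z)\,p(z)\,[f(\tau_z\sigma)-f(\sigma)].
\]

We begin with its equilibrium.

\begin{theorem}[Invariant measure]\label{thm:measure}
Assume \eqref{ass} with $\theta>1/2$. The environment process has exactly one invariant probability measure $\Q\ll\P$. This measure is ergodic and equivalent to $\P$. Its density $F$ satisfies
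\[
\E[F\log F]\leq C(d,q,\alpha,\lambda,K,\theta).
\]
\end{theorem}

To describe the scaling limit, set $X^N_t=N^{-1}X_{tN^\alpha}$ and
\begin{equation}\label{kappa}
\Psi(\xi)=\int_{\R^d}(1-\cos(\xi\cdot z))\,p(z)\,dz,\qquad \kappa=\int_\Omega\int_E\Lambda(\sigma_0,t)\,\nu(dt)\,\Q(d\sigma).
\end{equation}
Let $\{Y_t\}_{t\geq0}$ be the isotropic $\alpha$-stable process whose characteristic function at time $t$ is $e^{-t\kappa\Psi(\xi)}$.

\begin{theorem}[Invariance principle]\label{thm:ip}
Assume \eqref{ass} with $\theta>1/2$. For $\P$-almost every $\sigma$, under $\mathbf P_\sigma$,
\[
\{X^N_t\}_{t\geq0}\Rightarrow\{Y_t\}_{t\geq0},\qquad N\to\infty,
\]
in the Skorohod space $D([0,\infty),\R^d)$.
\end{theorem}

\begin{remark}\label{rem:finite}
Every positive H\"older function $\Lambda$ is admissible. In particular, if $\sigma$ takes finitely many values, then $\Lambda$ may be any positive matrix. With three values the walk is in general not reversible. Rates depending on finite neighborhoods of $x$ and $y$ are covered by increasing $q$.
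\end{remark}

The condition on $\theta$ cannot be weakened.

\begin{theorem}[Sharpness]\label{thm:counter}
Let $d\geq1$, $0<\alpha<1$ and $q=1$. There are a function $\Lambda$ satisfying \eqref{ass} with $\theta=1/2$ and a stationary ergodic law $\P$ such that, for $\P$-almost every $\sigma$, the law of $X^N_1$ under $\mathbf P_\sigma$ does not converge. The environment process has no invariant probability measure absolutely continuous with respect to $\P$.
\end{theorem}

Our last result concerns continuous space. Let $\{\sigma_x\}_{x\in\R^d}$ be an $E$-valued field which is stationary and ergodic under the translations of $\R^d$. Suppose that its paths are H\"older continuous with deterministic exponent and constant, and that $\Lambda$ is positive and H\"older continuous. Consider the operator
\begin{equation}\label{cont}
\varphi\mapsto\int_{\R^d}\Lambda(\sigma_x,\sigma_{x+z})\,p(z)\,[\varphi(x+z)-\varphi(x)]\,dz .
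\end{equation}
Its coefficient lies between two positive constants and is H\"older in $x$, uniformly in $z$. For such operators the martingale problem is well posed \cite{MP}, and the solution has a strictly positive transition density \cite{CZ}.

\begin{theorem}[Continuous space]\label{thm:cont}
The conclusions of Theorems \ref{thm:measure} and \ref{thm:ip} hold for the process with generator \eqref{cont}.
\end{theorem}

\section{Invariant measure}\label{sec:measure}

Throughout this section $\theta>1/2$. We write $A\lesssim B$ if $A\leq CB$ with $C$ depending only on $d,q,\alpha,\lambda,K,\theta$, and $A\asymp B$ if the bound holds in both directions. Theorem \ref{thm:measure} follows from an estimate for periodic environments which is uniform in the period.

Let $R=2^J$, let $V_R=[0,R)^d\cap\Z^d$, and suppose that $\sigma$ has period $R$ in each coordinate. The projection of the walk to the torus is irreducible. Let $m$ be its invariant density, normalized to have mean one on $V_R$ and extended periodically. Then
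\begin{equation}\label{stat}
\sum_{x\in\Z^d}m(x)L^\sigma\varphi(x)=0\qquad\text{for all finitely supported }\varphi .
\end{equation}

\begin{proposition}\label{pro:ent}
We have $R^{-d}\sum_{x\in V_R}m(x)\log m(x)\lesssim1$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
We periodize as in \cite{Law,PV}. For $\sigma\in\Omega$, let $\sigma^R$ be the periodic environment which agrees with $\sigma$ on $V_R$, and let $m_R(\sigma,\cdot)$ be its invariant density. Define
\[
F_R(\sigma)=R^{-d}\sum_{x\in V_R}m_R(\tau_{-x}\sigma,x).
\]
Then $\E[F_R]=1$. By Jensen's inequality and Proposition \ref{pro:ent}, $\E[F_R\log F_R]\lesssim1$. Hence a subsequence converges weakly in $L^1(\P)$ to a density $F$ with the same entropy bound.

Let $f$ be bounded and measurable, and let $\tilde f$ be the periodic extension of $x\mapsto f(\tau_x\sigma)$ from $V_R$. We have $\sum_{x\in V_R}m_R(\sigma,x)L^{\sigma^R}\tilde f(x)=0$. For $x\in V_R$, the sums defining $L^{\sigma^R}\tilde f(x)$ and $\mc Lf(\tau_x\sigma)$ differ only in the jumps that leave $V_R$. Therefore
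\[
\big|\E[F_R\,\mc Lf]\big|\lesssim \sup|f|\;\E\Big[R^{-d}\sum_{x\in V_R}m_R(\sigma,x)\sum_{y\notin V_R}p(y-x)\Big].
\]
The inner sum is bounded, and its average over $x\in V_R$ tends to zero. Proposition \ref{pro:ent} makes the densities $m_R$ uniformly integrable, so the right side tends to zero. Thus $\Q=F\P$ is invariant. Up to this point we have used only a measure preserving action of $\Z^d$ and a stationary field.

The remaining claims follow by a standard argument \cite{Koz}, which applies to any invariant density $F$. Invariance means that, almost surely,
\[
F(\sigma)\sum_z\Lambda(\sigma_0,\sigma_z)p(z)=\sum_zF(\tau_z\sigma)\Lambda(\sigma_z,\sigma_0)p(z).
\]
Hence $\{F=0\}$ is shift invariant, and so it is a null set. If $f$ is bounded and $\mc Lf=0$ almost surely, then
\[
0=\int\big(\mc Lf^2-2f\mc Lf\big)\,d\Q\geq\lambda\sum_zp(z)\int(f\circ\tau_z-f)^2\,d\Q ,
\]
so $f$ is constant. This proves ergodicity. Two equivalent ergodic measures coincide, which proves uniqueness.
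\end{proof}

In the remainder of the section $\sigma$ is a fixed environment of period $R$.

\subsection{Averages on dyadic scales}

A \emph{node} of level $n\geq0$ is a pair $I=(x_I,n)$ with $x_I\in2^n\Z^d$. The distance between two nodes is the distance between their centers $x_I$. Let
\[
B(y)=\prod_{i=1}^d(1-|y_i|)_+,\qquad B_I(y)=2^{-nd}B\big(2^{-n}(y-x_I)\big).
\]
Each $B_I$ is a probability on $\Z^d$, and at level zero it is a point mass. If $n\geq1$, the \emph{children} of $I$ are the nodes $I'=(x_I+2^{n-1}e,n-1)$ with $e\in\{-1,0,1\}^d$, and we put $P(I,I')=\prod_i2^{-1-|e_i|}$. All other entries of $P$ are zero. Thus $P$ describes a Markov chain which descends one level at each step and is killed after level zero. Checking one coordinate at a time gives
\begin{equation}\label{refine}
B_I=\sum_{I'}P(I,I')B_{I'}\quad(n\geq1),\qquad\qquad \sum_IP^l(I,I')=2^{-ld}.
\end{equation}
The chain started at $I$ stays within distance $2^n$ of $I$.

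Let $h(y)$ be the point mass at $\sigma_y\in E$, and define
\[
u(I)=\sum_yB_I(y)m(y),\qquad h(I)=\sum_yB_I(y)h(y),\qquad g(I)=\frac1{u(I)}\sum_yB_I(y)m(y)h(y).
\]
Both $h(I)$ and $g(I)$ are probability measures on $E$. Put
\[
Z(I,I')=u(I')/u(I),\qquad Q(I,I')=P(I,I')Z(I,I').
\]
By \eqref{refine}, $Q$ is again a transition kernel, $h$ is a martingale along the $P$-chain, and $g$ is a martingale along the $Q$-chain.

Let $f\geq0$ be a function on nodes, and let $\mc N$ be a set of nodes of level $n-l$ within distance $\rho2^n$ of a point $x$. The second identity in \eqref{refine} gives
\begin{equation}\label{cover}
2^{-ld}\sum_{I'\in\mc N}u(I')f(I')\leq\sum_{I''}u(I'')\,Q^lf(I''),
\end{equation}
where $I''$ runs over the nodes of level $n$ within distance $(\rho+1)2^n$ of $x$. The same inequality holds with $(1,P)$ in place of $(u,Q)$.

We first show that $m$ is doubling. Let $W_s(y)=s^\alpha(s+|y|)^{-d-\alpha}$.

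\begin{lemma}\label{lem:doubling}
Let $I$ have level $n$. If $|x-x_I|\leq20\cdot2^n$, then $u(I)\asymp\sum_ym(y)W_{2^n}(y-x)$. If $k\geq0$ and $I''$ has level $n+k$ and lies within distance $20\cdot2^{n+k}$ of $I$, then
\begin{equation}\label{doubling}
2^{-kd}u(I)\lesssim u(I'')\lesssim2^{k\alpha}u(I).
\end{equation}
In particular, $Z(I,I')\asymp1$ for every child $I'$ of $I$.
\end{lemma}

\begin{proof}
Let $s=\max\{1,2^{n-1}\}$ and $\varphi(y)=(1-|y-x_I|/s)_+$. Since $\alpha<1$,
\[
|L^\sigma\varphi|\lesssim\sum_zp(z)\min\{1,|z|/s\}\lesssim s^{-\alpha}.
\]
For $|y-x_I|\geq s$ we have $L^\sigma\varphi(y)\gtrsim s^d|y-x_I|^{-d-\alpha}$. So \eqref{stat} yields
\[
\sum_ym(y)W_s(y-x_I)\lesssim s^{-d}\sum_{|y-x_I|<s}m(y)\lesssim u(I).
\]
The reverse bound holds because $B_I\lesssim W_s(\cdot-x_I)$. As $W_s(\cdot-x_I)\asymp W_{2^n}(\cdot-x)$, the first claim follows. It implies \eqref{doubling}, since $2^{-kd}W_s\leq W_{2^ks}\leq2^{k\alpha}W_s$ for all $s$.
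\end{proof}

\subsection{Carleson bounds}

We extend $\Lambda$ bilinearly to signed measures on $E$, and we use the seminorm
\begin{equation}\label{norm}
\|\mu\|=\sup_{t\in E}\max\Big\{\Big|\int\Lambda(s,t)\,\mu(ds)\Big|,\ \Big|\int\Lambda(t,s)\,\mu(ds)\Big|\Big\}.
\end{equation}
With maxima taken over the children of $I$, and with the value zero at level zero, let
\[
\beta(I)=\max_{I'}|Z(I,I')-1|^2,\qquad b(I)=\max_{I'}\|g(I')-g(I)\|^2,\qquad a_0(I)=\max_{I'}\|h(I')-h(I)\|^2 .
\]

We also need a version of $a_0$ for general test functions, modeled on the intrinsic square function of Wilson \cite{Wil}. A \emph{bump} at a node $I$ of level $n$ is a function $w:\Z^d\to\R$ which vanishes for $|y-x_I|>8\cdot2^n$ and has Lipschitz constant at most $2^{-n(d+1)}$. Every bump satisfies $\sum_y|w(y)|\lesssim1$. Let
\[
a(I)=\sup\Big\{\Big\|\sum_yw(y)h(y)\Big\|^2:\ w\text{ is a bump at }I,\ \sum_yw(y)=0\Big\}.
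\]
Applying this definition to $w-(\sum w)B_I$, we obtain for every bump $w$ at $I$
\begin{equation}\label{bump}
\Big\|\sum_yw(y)\big(h(y)-h(I)\big)\Big\|\lesssim\sqrt{a(I)}.
\end{equation}
In particular, if $I'$ has level $n-1$, $n$ or $n+1$ and lies within distance $4\cdot2^n$ of $I$, then
\begin{equation}\label{neighbor}
\|h(I')-h(I)\|\lesssim\sqrt{a(I)}.
\end{equation}

For $f\geq0$ and $S\in\{P,Q\}$, define the \emph{Carleson norm}
\[
[f]_S=\sup_I\sum_{l\geq0}S^lf(I).
\]
It satisfies $\sup f\leq[f]_S$ and $[Sf]_S\leq[f]_S$. For $k\geq0$ and $I$ of level $n$, let $U_kf(I)$ be the sum of $f$ over the nodes of level $n+k$ within distance $10\cdot2^{n+k}$ of $I$. This sum has a bounded number of terms.

\begin{lemma}\label{lem:carleson}
\begin{enumerate}[(i)]
\item For $S\in\{P,Q\}$ we have $[U_kf]_S\lesssim(1+k)[f]_S$.
\item We have $[b]_Q\lesssim1$ and $[a]_P\lesssim1$.
\end{enumerate}
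\end{lemma}

\begin{proof}
(i) We treat $Q$. For $P$, replace $u$ by $1$. Let $I$ have level $n$. Each term $Q^lU_kf(I)$ with $l<k$ is at most $C\sup f$. Now let $l=k+i\leq n$ with $i\geq0$. The positions of the chain at times $i$ and $l$ are within distance $2^{n-i}$ of each other. Hence $U_kf$ at time $l$ is at most the sum of $f$ over the nodes of level $n-i$ within distance $11\cdot2^{n-i}$ of the position at time $i$. We use $P^i\leq2^{-id}$, then \eqref{doubling} and \eqref{cover}, to get
\[
Q^lU_kf(I)\lesssim\frac{2^{-id}}{u(I)}\sum_{I'}u(I')f(I')\lesssim\sum_{I''}Q^if(I'').
\]
Here $I'$ has level $n-i$ and lies within $12\cdot2^n$ of $I$, while $I''$ has level $n$ and lies within $13\cdot2^n$ of $I$. Summing over $i$ proves (i).

(ii) Under both kernels, every child has probability bounded below. Lemma \ref{lem:mart}, applied to the two martingales, gives $[b]_Q\lesssim1$ and $[a_0]_P\lesssim1$.

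To pass from $a_0$ to $a$, let $H_j(y)=2^{jd}\sum_IB_I(y)h(I)$, where the sum is over the nodes of level $j$. This is a convex combination, and $H_0(y)=h(y)$. By \eqref{refine}, $H_{j-1}-H_j$ is the sum over the same nodes of
\[
D_I(y)=2^{jd}\sum_{I'}P(I,I')B_{I'}(y)\big(h(I')-h(I)\big).
\]
The function $D_I$ is supported within $2^j$ of $x_I$. It satisfies $\sum_yD_I(y)=0$ and $\sum_y\|D_I(y)\|\leq2^{jd}\sqrt{a_0(I)}$.

Let $w$ be a bump with zero sum at a node $I$ of level $n$. If $I'$ has level $n-l\geq1$, then subtracting $w(x_{I'})$ gives
\[
\Big\|\sum_yw(y)D_{I'}(y)\Big\|\leq2^{-l}2^{-ld}\sqrt{a_0(I')}.
\]
The left side vanishes unless $I'$ lies within $9\cdot2^n$ of $I$. Next, $\sum wH_n=\sum w\,(H_n-h(I))$. Two nodes of level $n$ whose centers differ by $2^n$ in a single coordinate have a common parent. So this last sum has seminorm at most $CU_1\sqrt{a_0}(I)$. Together with \eqref{cover} for $P$, these bounds give
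\[
\sqrt a\lesssim U_1\sqrt{a_0}+\sum_{l\geq0}2^{-l}U_0P^l\sqrt{a_0}.
\]
By the Cauchy--Schwarz inequality the same bound holds without the square roots. Part (i) now gives $[a]_P\lesssim1$.
\end{proof}

\subsection{The entropy bound}

Set $\gamma=\frac12\min\{\alpha,1-\alpha\}$. The next lemma is the central estimate. We first show how it gives the proposition, and we prove it in the next subsection.

\begin{lemma}\label{lem:local}
For every node $I$ of level $n$,
\begin{equation}\label{local}
\beta(I)\lesssim b(I)+2^{-\gamma n}+\sum_{k,l\geq0}2^{-\gamma(k+l)}U_kQ^la(I).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{pro:ent}]
In \eqref{local} the function $a$ is averaged with $Q$, whereas it is controlled under $P$. We correct this by means of the entrywise minimum $G=\min\{P,Q\}$. Let $1+\eta=2^{\gamma/2}$. For $z\geq0$,
\[
z\leq(1+\eta)\min\{1,z\}+(z-1)^2/(4\eta).
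\]
Hence $Qf\leq(1+\eta)Gf+(4\eta)^{-1}(\sup f)\beta$ for $f\geq0$. Since $a\lesssim1$, iteration gives
\[
Q^la\leq2^{\gamma l/2}\Big(P^la+C\sum_{i<l}G^i\beta\Big).
\]
We insert this in \eqref{local} for $l>l_0$, and we use $Q^la\leq C^lP^la$ for $l\leq l_0$. The result is
\begin{equation}\label{recursion}
\beta\leq f_0+Cb+\mc T\beta,\qquad\mc T=C\sum_{k\geq0}\sum_{l>l_0}\sum_{i<l}2^{-\gamma k-\gamma l/2}\,U_kG^i,
\end{equation}
where
\[
f_0(I)=C2^{-\gamma n}+C(l_0)\sum_{k,l\geq0}2^{-\gamma k-\gamma l/2}U_kP^la(I).
\]
Since $G\leq P$ and $G\leq Q$, the kernel $G$ does not increase either Carleson norm. By Lemma \ref{lem:carleson}(i), we can fix $l_0\lesssim1$ such that $[\mc Tf]_S\leq\frac12[f]_S$ for both $S=P$ and $S=Q$. The same lemma then gives $[f_0]_P\lesssim1$.

For a node of level at least $J$, the measure $B_I$ is uniform modulo $R$, so $u(I)=1$. Thus $\beta$ vanishes above level $J$, and $[\beta]_P<\infty$. It follows that $\mc T^j\beta\to0$. Iterating \eqref{recursion}, we obtain
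\[
\beta\leq f_1+f_2,\qquad f_1=\sum_{j\geq0}\mc T^jf_0,\qquad f_2=C\sum_{j\geq0}\mc T^jb,
\]
with $[f_1]_P\lesssim1$ and $[f_2]_Q\lesssim1$.

Start both chains from the node $(0,J)$. The density of the $Q$-path with respect to the $P$-path telescopes to the value of $m$ at the endpoint. Under $P$ this endpoint is uniform modulo $R$. So the relative entropy of the two path laws equals $R^{-d}\sum_{V_R}m\log m$, and Lemma \ref{lem:entropy} bounds it.
\end{proof}

\subsection{The estimate at one scale}

\begin{proof}[Proof of Lemma \ref{lem:local}]
We may assume $n\geq1$. Write $r=2^n$ and $x_0=x_I$, and fix a child $I'=(x_0+re/2,n-1)$. For $x\in\Z^d$, let $I_j(x)$ be the node of level $j$ whose center $c$ satisfies $x\in c+[0,2^j)^d$. For bounded Lipschitz functions on $\R^d$, put
\[
\mc A\varphi(x)=\int_{\R^d}p(z)[\varphi(x+z)-\varphi(x)]\,dz .
\]

\smallskip\noindent\emph{Step 1: the test functions.}
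The function $\psi(y)=2^dB(2y-e)-B(y)$ is Lipschitz, is supported in $[-1,1]^d$, and has integral zero. Let $\Phi$ be the multiple of the Riesz potential $|\cdot|_2^{\alpha-d}*\psi$ for which $\mc A\Phi=\psi$; see \cite[Chapter V]{Ste}. The function $\Phi$ is Lipschitz, and the vanishing integral gives
\[
|\Phi(y)|\lesssim(1+|y|)^{\alpha-d-1},\qquad|\nabla\Phi(y)|\lesssim(1+|y|)^{\alpha-d-2}.
\]
Let $\chi_0(y)=\min\{1,(2-|y|)_+\}$, and let $\chi_i(y)=\chi_0(2^{-i}y)-\chi_0(2^{1-i}y)$ for $i\geq1$. These functions sum to one. For $i\geq1$, the function $\chi_i$ is supported in $2^{i-1}\leq|y|\leq2^{i+1}$. Define $\varphi_k$ by
\[
\varphi_k(x_0+ry)=2^kr^{\alpha-d}\Phi(y)\chi_k(2y).
\]
With $s=2^kr$, the function $\varphi_k$ vanishes for $|x-x_0|\geq s$, and
\begin{equation}\label{phik}
|\varphi_k|\lesssim s^{\alpha-d},\qquad|\nabla\varphi_k|\lesssim s^{\alpha-d-1}.
\end{equation}
By scaling,
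\begin{equation}\label{sumk}
\sum_{k\geq0}2^{-k}\mc A\varphi_k=B_{I'}-B_I .
\end{equation}

\smallskip\noindent\emph{Step 2: freezing the point of arrival.}
Fix $k$, and write $N=n+k$, $s=2^N$ and $\ell(x,y)=p(y-x)[\varphi_k(y)-\varphi_k(x)]$. From \eqref{phik} and $\alpha<1$,
\begin{equation}\label{ell}
\sum_y|\ell(x,y)|\lesssim W_s(x-x_0),\qquad\Big|\sum_y\ell(x,y)-\mc A\varphi_k(x)\Big|\lesssim s^{\alpha-1}W_s(x-x_0).
\end{equation}
To see the second bound, compare the sum and the integral on unit cubes centered at lattice points. The integrand of $\mc A\varphi_k(x)$ has gradient $O(s^{\alpha-d-1}|z|^{-d-\alpha})$, and the cube at the origin contributes $O(s^{\alpha-d-1})$. This suffices if $|x-x_0|\leq4s$. Otherwise only $O(s^d)$ cubes contribute, and on them $|z|\asymp|x-x_0|$.

Put
\[
\Xi(x)=\Big\|\sum_y\ell(x,y)\big(h(y)-h(I_N(x_0))\big)\Big\| .
\]
Equation \eqref{stat} reads $\sum_{x,y}m(x)\ell(x,y)\Lambda(h(x),h(y))=0$. We replace $h(y)$ by $h(I)$ in it. By \eqref{neighbor} and Lemma \ref{lem:doubling},
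\[
\|h(I_N(x_0))-h(I)\|\lesssim\sum_{j\leq k}U_j\sqrt a(I),\qquad\sum_xm(x)W_s(x-x_0)\lesssim2^{k\alpha}u(I).
\]
Together with \eqref{ell}, this gives
\begin{equation}\label{freeze}
\Big|\sum_xm(x)\,\mc A\varphi_k(x)\,\Lambda(h(x),h(I))\Big|\lesssim2^{k\alpha}u(I)\Big(r^{\alpha-1}+\sum_{j\leq k}U_j\sqrt a(I)\Big)+\sum_xm(x)\Xi(x).
\end{equation}

\smallskip\noindent\emph{Step 3: the term $\Xi$.}
Suppose first that $|x-x_0|>2s$. Then $\ell(x,\cdot)=p(\cdot-x)\varphi_k$ is $CW_s(x-x_0)$ times a bump at $I_N(x_0)$. By \eqref{bump}, these points contribute at most $C2^{k\alpha}u(I)U_k\sqrt a(I)$ to the last sum in \eqref{freeze}.

Now let $|x-x_0|\leq2s$. We claim that $y\mapsto\ell(x,y)\chi_i(y-x)$ is $Cs^{-d}2^{-2\gamma|i-N|}$ times a bump at $I_i(x)$. If $i\leq N+2$, its Lipschitz constant is at most a constant times
\[
s^{\alpha-d-1}2^{-i(d+\alpha)}=s^{-d}\,2^{(i-N)(1-\alpha)}\,2^{-i(d+1)} .
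\]
If $i\geq N+3$, then $\varphi_k(y)=0$ on its support, and its Lipschitz constant is at most a constant times
\[
s^{\alpha-d}2^{-i(d+\alpha+1)}=s^{-d}\,2^{-(i-N)\alpha}\,2^{-i(d+1)} .
\]
This proves the claim. By \eqref{neighbor}, $\|h(I_i(x))-h(I_N(x_0))\|$ is at most a constant times the sum of $\sqrt{a(I_j(x))}$ over the levels $j$ between $i$ and $N$, both included. We apply \eqref{bump} and sum over $i$ to get
\[
\Xi(x)\lesssim s^{-d}\sum_{j\geq0}2^{-2\gamma|j-N|}\sqrt{a(I_j(x))}.
\]
For $j\geq N$ we have $\sqrt{a(I_j(x))}\leq U_{j-n}\sqrt a(I)$. For $j=N-l$, the set $\{x:I_j(x)=I^*\}$ has $m$-mass at most $C2^{jd}u(I^*)$, by Lemma \ref{lem:doubling}. Hence \eqref{cover} and \eqref{doubling} give
\[
s^{-d}\sum_{|x-x_0|\leq2s}m(x)\sqrt{a(I_{N-l}(x))}\lesssim2^{k\alpha}u(I)\,U_kQ^l\sqrt a(I).
\]
We conclude that
\begin{equation}\label{Xi}
\sum_xm(x)\Xi(x)\lesssim2^{k\alpha}u(I)\sum_{l\geq0}2^{-2\gamma l}\big(U_{k+l}\sqrt a(I)+U_kQ^l\sqrt a(I)\big).
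\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
Multiply \eqref{freeze} by $2^{-k}/u(I)$ and sum over $k$. By \eqref{sumk}, \eqref{Xi} and $1-\alpha\geq2\gamma$,
\[
\big|\Lambda\big(Zg(I')-g(I),\,h(I)\big)\big|\lesssim2^{-\gamma n}+\sum_{k,l\geq0}2^{-\gamma(k+l)}U_kQ^l\sqrt a(I),
\]
where $Z=Z(I,I')$. The expression inside the absolute value equals
\[
(Z-1)\,\Lambda(g(I),h(I))+Z\,\Lambda\big(g(I')-g(I),h(I)\big).
\]
Here $\Lambda(g(I),h(I))\geq\lambda$, and the second term is $O(\sqrt{b(I)})$. This bounds $|Z-1|$. Squaring and using the Cauchy--Schwarz inequality gives \eqref{local}.
\end{proof}

\section{Invariance Principle}\label{sec:ip}

Theorem \ref{thm:ip} follows from Proposition \ref{pro:fdd} below and the tightness proved in Section \ref{sec:tight}. These two sections use only that $\Lambda$ is positive and continuous, and that there is an ergodic invariant measure $\Q$ equivalent to $\P$.

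\begin{proposition}\label{pro:fdd}
For $\P$-almost every $\sigma$, all $0=t_0<t_1<\dots<t_k$, and all $\xi_1,\dots,\xi_k\in\R^d$ with rational coordinates,
\[
\lim_{N\to\infty}\mathbf E_\sigma\Big[\exp\Big\{i\sum_{j=1}^k\xi_j\cdot(X^N_{t_j}-X^N_{t_{j-1}})\Big\}\Big]=\exp\Big\{-\kappa\sum_{j=1}^k(t_j-t_{j-1})\Psi(\xi_j)\Big\}.
\]
\end{proposition}

\begin{proof}
Let $v(z)=(e^{i\xi\cdot z}-1)p(z)$ and
\[
\Gamma_N^\xi(\sigma)=N^\alpha\sum_z\Lambda(\sigma_0,\sigma_z)p(z)\big(e^{i\xi\cdot z/N}-1\big)=N^{-d}\sum_zv(z/N)\Lambda(\sigma_0,\sigma_z).
\]
Since $\alpha<1$, we have $|\Gamma_N^\xi|\leq C(\xi)$. The terms with $|z|\leq\varepsilon N$ or $|z|\geq N/\varepsilon$ contribute $O(\varepsilon^{1-\alpha}+\varepsilon^\alpha)$. On the remaining region we approximate $v$ uniformly by step functions on boxes with rational corners. We apply the multiparameter ergodic theorem to these boxes and to a countable dense subset of $C(E)$. This gives, $\P$-almost surely,
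\[
\Gamma_N^\xi(\sigma)\to\Gamma^\xi(\sigma):=-\Psi(\xi)\int_E\Lambda(\sigma_0,t)\,\nu(dt).
\]
Now apply the ergodic theorem for the environment process to $\Gamma^\xi$ and to $\sup_{N\geq M}|\Gamma_N^\xi-\Gamma^\xi|$, and let $M\to\infty$. For $\P$-almost every $\sigma$ we obtain, $\mathbf P_\sigma$-almost surely,
\begin{equation}\label{comp}
\lim_{N\to\infty}\int_0^t\Gamma_N^\xi\big(\sigma(sN^\alpha)\big)\,ds=-t\kappa\Psi(\xi)\qquad\text{for all }t\geq0\text{ and all rational }\xi .
\end{equation}

The process
\[
\mc M_t^\xi=\exp\Big\{i\xi\cdot X_t^N-\int_0^t\Gamma_N^\xi\big(\sigma(sN^\alpha)\big)\,ds\Big\}
\]
is a martingale under $\mathbf P_\sigma$. Hence $\prod_j\mc M^{\xi_j}_{t_j}/\mc M^{\xi_j}_{t_{j-1}}$ has mean one. The integrals in this product are bounded uniformly in $N$, and by \eqref{comp} they converge to constants. The claim follows by bounded convergence.
\end{proof}

\section{Tightness}\label{sec:tight}

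\begin{lemma}[Tightness]\label{lem:tight}
For every $\sigma$, the laws of the processes $X^N$ under $\mathbf P_\sigma$ are tight in $D([0,\infty),\R^d)$.
\end{lemma}

\begin{proof}
Let $\tau$ be a bounded stopping time, and let $\delta,M>0$. The function $z\mapsto\min\{1,|z|/M\}$ is subadditive. Summing over the jumps gives
\[
\mathbf E_\sigma\Big[\min\Big\{1,\ \sup_{t\leq\delta}\frac{|X^N_{\tau+t}-X^N_\tau|}M\Big\}\Big]\leq K\delta N^\alpha\sum_zp(z)\min\Big\{1,\frac{|z|}{MN}\Big\}\leq C\delta M^{-\alpha}.
\]
Taking $\tau=0$ and $M\to\infty$ gives compact containment. Taking $M$ fixed and $\delta\to0$ gives Aldous' condition \cite[Theorem 16.10]{Bil}.
\end{proof}

Tightness makes the characteristic functions in Proposition \ref{pro:fdd} equicontinuous, so the convergence there extends to all $\xi_j$. This completes the proof of Theorem \ref{thm:ip}.

\section{The case $\theta=1/2$}\label{sec:counter}

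To prove Theorem \ref{thm:counter}, we build periodic walks which spend a fixed fraction of their time in sets of arbitrarily small density. We then change the speed of the walk on these sets.

\subsection{Concentration on sparse sets}

Let $\G$ be the group of $4$-adic integers. For $k\geq6$ put $R_k=4^{2^{k+1}}$. For $2^k\leq j<2^{k+1}$ put
\[
\delta_j=2^{-k/2},\qquad\xi_j=2\pi4^{-j},
\]
and let $S_j$ be the set of elements of $\G$ congruent modulo $R_k$ to an integer $z$ with $4^{j-1}\leq|z|\leq3\cdot4^{j-1}$. These sets are symmetric, and for fixed $k$ they are disjoint. Hence the function
\[
e_k(s,t)=\sum_{2^k\leq j<2^{k+1}}\delta_j\cos(\xi_js)\,\mathbf 1\{t-s\in S_j\},\qquad s,t\in\G,
\]
is bounded by $2^{-k/2}$ in absolute value. It depends only on the residues of $s$ and $t$ modulo $R_k$. For $\mc K\subset\{6,7,\dots\}$, let $\Lambda_{\mc K}=1-\sum_{k\in\mc K}e_k$. Since $\sum_{k\geq6}2^{-k/2}<1/2$, this function takes values in $[1/2,3/2]$.

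Let $\mc K$ be finite with $M\geq1$ elements, and let $R=R_{\max\mc K}$. Consider the chain on $\Z/R\Z$ which, for each $z\in\Z^d$, jumps from $s$ to $s+z_1$ at rate $\Lambda_{\mc K}(s,s+z_1)p(z)$. Denote its invariant law by $\mu_{\mc K}$.

\begin{lemma}\label{lem:sparse}
There is a set $A\subset\Z/R\Z$ of density at most $C/M$ such that $\mu_{\mc K}(A)\geq c_0$. The constants $C$ and $c_0>0$ depend only on $d$ and $\alpha$.
\end{lemma}

\begin{proof}
Below, the indices $i,j,l$ run over the intervals $[2^k,2^{k+1})$ with $k\in\mc K$. Frequencies $\xi$ are multiples of $2\pi/R$, taken modulo $2\pi$. Let $\hat\mu$ be the characteristic function of $\mu_{\mc K}$. For $\xi\neq0$ put
\[
\rho_j(\xi)=\frac{\sum_{z:\,z_1\in S_j}p(z)(1-\cos\xi z_1)}{\sum_zp(z)(1-\cos\xi z_1)}.
\]
We test the invariance of $\mu_{\mc K}$ against the character of frequency $\xi$. By the symmetry of $S_j$, this gives
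\[
\hat\mu(\xi)=\sum_j\tfrac12\delta_j\rho_j(\xi)\big[\hat\mu(\xi+\xi_j)+\hat\mu(\xi-\xi_j)\big]\quad(\xi\neq0),\qquad\hat\mu(0)=1.
\]
Give the step from $\xi$ to $\xi\pm\xi_j$ the weight $\frac12\delta_j\rho_j(\xi)\geq0$. For each $k$, the numbers $\rho_j(\xi)$ with $2^k\leq j<2^{k+1}$ sum to at most one. So the steps out of $\xi$ have total weight at most $1/2$, and those of index at least $j$ have total weight at most $4\delta_j$. By iteration, $\hat\mu(\xi)$ is the total weight of the paths from $\xi$ stopped at their first visit to $0$.

On $S_j$ we have $\cos\xi_jz_1\leq0$. Hence the numerator of $\rho_j(\xi_j)$ is at least $c4^{-j\alpha}$, while its denominator is at most $C4^{-j\alpha}$. The path of length one therefore gives $\hat\mu(\xi_j)\geq c_1\delta_j$.

Let $i<j$, and consider a path from $\xi_i\pm\xi_j$ to $0$. It contains a step of some index $l\geq j$, because its starting point is not a multiple of $4\xi_j$. It contains another step of index at least $i$, because $\xi_i\pm\xi_j\pm\xi_l$ lies in $[\xi_i/2,3\xi_i/2]$ and is not a multiple of $4\xi_i$. Summing over the length of the path and the positions of these two steps, we get
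\[
0\leq\hat\mu(\xi_i\pm\xi_j)\leq16\,\delta_i\delta_j\sum_{n\geq2}n^22^{2-n}\leq C\delta_i\delta_j .
\]

Let $V(s)=\sum_j\delta_j\cos(\xi_js)$. Since $\sum_j\delta_j^2=M$, the two bounds show that $\mu_{\mc K}(V)\geq c_1M$ and $\mu_{\mc K}(V^2)\leq CM^2$. Set $A=\{V\geq c_1M/2\}$. Then
\[
c_1M/2\leq\big(\mu_{\mc K}(V^2)\,\mu_{\mc K}(A)\big)^{1/2},
\]
so $\mu_{\mc K}(A)\geq c_0$. Under the uniform law, $V^2$ has mean $M/2$. Chebyshev's inequality bounds the density of $A$.
\end{proof}

\subsection{Construction of the environment}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $\zeta$ be distributed according to Haar measure on $\G$. The field $\zeta_x=\zeta+x_1$, $x\in\Z^d$, is stationary and ergodic. Given $\mc K$ and a measurable function $v:\G\to\{1,2\}$, the \emph{$(\mc K,v)$-walk} jumps from $x$ to $y$ at rate $v(\zeta_x)\Lambda_{\mc K}(\zeta_x,\zeta_y)p(y-x)$.

Suppose that $\mc K$ is finite and that $v$ depends only on the residue modulo $R$. By Remark \ref{rem:finite}, Theorem \ref{thm:ip} applies. The residue seen from the walker has invariant law proportional to $\mu_{\mc K}/v$. So \eqref{kappa} becomes
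\[
\kappa(\mc K,v)=\mu_{\mc K}(\bar\Lambda)/\mu_{\mc K}(1/v),
\]
where $\bar\Lambda(s)\geq1/2$ is the average of $\Lambda_{\mc K}(s,\cdot)$. Let $A$ be the set from Lemma \ref{lem:sparse}. If $v$ is fixed outside $A$, then the choices $v=1$ and $v=2$ on $A$ give values of $\kappa$ which differ by at least $c_0/4$.

We now proceed by induction, starting from $\mc K_0=\emptyset$, $v_0=1$ and $\kappa_0=N_0=r_0=1$. At step $n\geq1$ we make three choices.
\begin{enumerate}[(i)]
\item We obtain $\mc K_n$ by adding to $\mc K_{n-1}$ finitely many larger integers. We take them so large that the sum of $2^{-k/2}$ over the new elements is at most $2^{-n}N_{n-1}^{-\alpha}$. We take so many of them that the set $A_n$ from Lemma \ref{lem:sparse}, viewed in $\G$, has Haar measure at most $2^{-n}/(2r_{n-1}+1)$.
\item We let $v_n=v_{n-1}$ outside $A_n$. On $A_n$ we give $v_n$ a constant value for which $\kappa_n=\kappa(\mc K_n,v_n)$ satisfies $|\kappa_n-\kappa_{n-1}|\geq c_0/8$.
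\item Let $\xi=(1,0,\dots,0)$. We choose an integer $N_n>N_{n-1}$ such that, for the $(\mc K_n,v_n)$-walk, the mean of $\exp\{i\xi\cdot X_1^{N_n}\}$ is within $2^{-n}$ of $e^{-\kappa_n\Psi(\xi)}$. We then choose an integer $r_n>r_{n-1}$ such that this walk stays in $\{|x_1|\leq r_n\}$ up to time $N_n^\alpha$ with probability at least $1-2^{-n}$. Both choices can be made uniformly in $\zeta$, since only finitely many residues are involved.
\end{enumerate}

Let $\mc K=\bigcup_n\mc K_n$. By the Borel--Cantelli lemma, $v_n$ is eventually constant at almost every point of $\G$. Call the limit $v$. The probability that $\zeta_x\in\bigcup_{i>n}A_i$ for some $x$ with $|x_1|\leq r_n$ is at most $2^{-n}$. So, almost surely, $v(\zeta_x)=v_n(\zeta_x)$ on this slab for all large $n$. Moreover, $|\Lambda_{\mc K}-\Lambda_{\mc K_n}|\leq2^{-n}N_n^{-\alpha}$. For such $n$, the $(\mc K,v)$-walk and the $(\mc K_n,v_n)$-walk can be coupled to agree up to time $N_n^\alpha$ with probability at least $1-C2^{-n}$. Thus, for the $(\mc K,v)$-walk and almost every $\zeta$, the mean of $\exp\{i\xi\cdot X_1^{N_n}\}$ equals $e^{-\kappa_n\Psi(\xi)}+o(1)$. Since $\kappa_n\in[1/2,3]$, choice (ii) shows that this sequence does not converge.

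It remains to put the example in the form \eqref{ass}. Map $(c,s)\in\{1,2\}\times\G$ to the point $\iota(c,s)\in[0,1]$ with base eight digits $2c,2s_0,2s_1,\dots$, where $s_0,s_1,\dots$ are the $4$-adic digits of $s$. Two image points which first differ in the $n$-th digit are at distance at least $8^{-n}$. Define
\[
\sigma_x=\iota(v(\zeta_x),\zeta_x),\qquad\Lambda\big(\iota(c,s),\iota(c',t)\big)=c\,\Lambda_{\mc K}(s,t).
\]
If $s$ and $t$ are changed only after their first $n$ digits, then $\Lambda_{\mc K}(s,t)$ changes by at most
\[
2\sum_{k:\,2^{k+1}>n}2^{-k/2}\leq Cn^{-1/2}.
\]
Hence $\Lambda$ has the modulus of continuity $C(\log(e^2/\varepsilon))^{-1/2}$ on its domain. This modulus is concave on $(0,1]$, so McShane's formula extends $\Lambda$ to $[0,1]^2$ with the same modulus. We truncate the extension to $[1/2,3]$.

Finally, an absolutely continuous invariant probability measure would be ergodic and equivalent to $\P$, by the last part of the proof of Theorem \ref{thm:measure}. Sections \ref{sec:ip} and \ref{sec:tight} would then give convergence of $X_1^N$. So no such measure exists.
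\end{proof}

\section{The case of continuous space}\label{sec:cont}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
Now let $\Omega$ be the set of paths with the given H\"older bound. It is compact for locally uniform convergence. For $\varepsilon>0$, consider the walk on $\varepsilon\Z^d$ which jumps from $x$ to $y$ at rate $\varepsilon^d\Lambda(\sigma_x,\sigma_y)p(y-x)$. Let $T^\varepsilon_t$ be the semigroup of its environment process on $\Omega$, and let $T_t$ be the corresponding semigroup for \eqref{cont}.

The construction in the proof of Theorem \ref{thm:measure} applies to the action of $\varepsilon\Z^d$, since it did not use ergodicity. It gives invariant densities $F_\varepsilon$ for $T^\varepsilon_t$, with entropy bounded uniformly in $\varepsilon$. Let $F$ be a weak limit point in $L^1(\P)$ as $\varepsilon\to0$.

For fixed $\sigma$, the walks are tight by the proof of Lemma \ref{lem:tight}. On bounded Lipschitz functions their generators are Riemann sums which converge uniformly to \eqref{cont}. Since the martingale problem is well posed, the walks converge in law to its solution. So $T^\varepsilon_tf\to T_tf$ pointwise and boundedly for $f\in C(\Omega)$. By uniform integrability we may pass to the limit in $\E[F_\varepsilon T_t^\varepsilon f]=\E[F_\varepsilon f]$. Hence $\Q=F\P$ is invariant.

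Let $A\subset\Omega$ have positive $\P$-measure, and suppose that $T_1\mathbf 1_A=1$ almost everywhere on $A$. The transition density is positive. So, for almost every $\sigma\in A$, we have $\tau_x\sigma\in A$ for almost every $x$. The set of all $\sigma$ with this last property is translation invariant, and hence has full measure. By Fubini's theorem, $\P(A)=1$. Applied to $\{F>0\}$, this shows that $\Q$ is equivalent to $\P$. Applied to invariant sets, it shows that $\Q$ is ergodic. Uniqueness follows as before.

The process is the sum of its jumps, and its jump measure has compensator $\Lambda(\sigma_{X_t},\sigma_{X_t+z})p(z)\,dz\,dt$. The proofs of Proposition \ref{pro:fdd} and Lemma \ref{lem:tight} therefore apply, with integrals in place of the sums over $z$ and with the ergodic theorem for the action of $\R^d$.
\end{proof}

\appendix

\section{Tools}\label{sec:tools}

\subsection{Martingales of probability measures}

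The assumption $\theta>1/2$ enters only through the next lemma. Its proof combines Dudley's chaining \cite{Dud} with the entropy bound on the variation of a martingale of probabilities, for which see Neyman \cite{Ney}.

\begin{lemma}\label{lem:mart}
Assume \eqref{ass} with $\theta>1/2$. Let $\mu_0,\dots,\mu_n$ be a martingale on a finite probability space, with values in the probability measures on $E$. Then, for the seminorm \eqref{norm},
\[
\sum_{i<n}\mathrm E\|\mu_{i+1}-\mu_i\|^2\leq C(q,K,\theta).
\]
\end{lemma}

\begin{proof}
Let $\Pi_j$, $j\geq0$, be nested partitions of $E$ into cubes of side $2^{-2^j}$. Write $|\mu|_{\Pi_j}=\sum_{A\in\Pi_j}|\mu(A)|$. Let $f$ be $\Lambda(\cdot,t)$ or $\Lambda(t,\cdot)$, and let $f_j$ take on each cube of $\Pi_j$ the value of $f$ at its center. By \eqref{ass}, $\sup|f-f_j|\leq C2^{-j\theta}$. Writing $f=f_0+\sum_{j\geq1}(f_j-f_{j-1})$ gives
\[
\|\mu\|\leq C\sum_{j\geq0}2^{-j\theta}|\mu|_{\Pi_j}.
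\]
Let $\mc H_j(\mu)$ be the Shannon entropy of $\mu$ on $\Pi_j$, so that $0\leq\mc H_j\leq q2^j\log2$. By the martingale property, the mean relative entropy of $\mu_{i+1}$ with respect to $\mu_i$ on $\Pi_j$ equals $\mathrm E\mc H_j(\mu_i)-\mathrm E\mc H_j(\mu_{i+1})$. Pinsker's inequality therefore gives
\[
\sum_{i<n}\mathrm E|\mu_{i+1}-\mu_i|_{\Pi_j}^2\leq2q\,2^j\log2 .
\]
By Minkowski's inequality, the square root of the sum in the lemma is at most $C\sum_j2^{j(1/2-\theta)}$, which is finite.
\end{proof}

\subsection{Comparison of two path laws}

We use the notation $P$, $Q$, $Z$, $\beta$ and $[\cdot]_S$ of Section \ref{sec:measure}. The first half of the proof below is the argument for exponentials of BMO martingales \cite{Kaz}, followed by the reverse H\"older argument of Coifman and Fefferman \cite{CF}.

\begin{lemma}\label{lem:entropy}
Suppose that $C_1^{-1}\leq Z\leq C_1$ on all steps. Suppose also that $\beta\leq f_1+f_2$, where $f_1,f_2\geq0$ satisfy $[f_1]_P\leq C_1$ and $[f_2]_Q\leq C_1$. Then, from any starting node, the relative entropy $\mc H$ of the law of the $Q$-chain with respect to that of the $P$-chain is bounded by a constant depending only on $C_1$.
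\end{lemma}

\begin{proof}
Write $\mathrm E_P$ and $\mathrm E_Q$ for the expectations on the finite space of paths. The density of the second law with respect to the first is the product of $Z$ along the path. We write it as $DD'$, where $D$ collects the steps out of nodes with $f_1\geq f_2$, and $D'$ collects the other steps.

The mean of $\log Z$ over a $Q$-step out of $I$ is at most $\sum_{I'}P(I,I')Z(Z-1)\leq\beta(I)$. At the nodes which contribute to $D'$ we have $\beta\leq2f_2$. Hence
\begin{equation}\label{Dprime}
\mathrm E_Q\log D'\leq2C_1 .
\end{equation}

The partial products $D_j$ of $D$ form a martingale under $P$, with $D_0=1$. For $z\geq C_1^{-1}$ we have $\log z\geq z-1-C(z-1)^2$. At the nodes which contribute to $D$ we have $\beta\leq2f_1$. So, given the path up to any time $j$, the conditional $P$-mean of $\log(D/D_j)$ is at least $-C_2$, where $C_2$ depends only on $C_1$. The conditional mean of its positive part is at most one. By Markov's inequality, $D\geq\delta D_j$ with conditional probability at least $1/2$, where $\delta=e^{-2(C_2+1)}$.

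For $t\geq1$, let $\tau$ be the first time at which $D_j>t$. Then $D_\tau\leq C_1t$ on $\{\tau<\infty\}$, and so
\[
\mathrm E_P[D\,\mathbf 1_{\{D>t\}}]\leq\mathrm E_P[D_\tau\mathbf 1_{\{\tau<\infty\}}]\leq2C_1t\,\mathrm E_P[\mathbf 1_{\{D>\delta t\}}].
\]
Multiplying by $\varepsilon t^{\varepsilon-1}$ and integrating over $t\geq1$, we get
\[
\mathrm E_PD^{1+\varepsilon}\leq1+2C_1\varepsilon\,\delta^{-1-\varepsilon}\,\mathrm E_PD^{1+\varepsilon}.
\]
Thus $\mathrm E_PD^{1+\varepsilon}\leq2$ for some $\varepsilon>0$ depending only on $C_1$. The entropy inequality now gives $(1+\varepsilon)\mathrm E_Q\log D\leq\mc H+\log2$. With \eqref{Dprime},
\[
\mc H=\mathrm E_Q\log D+\mathrm E_Q\log D'\leq\frac{\mc H+\log2}{1+\varepsilon}+2C_1 .
\]
Since $\mc H$ is finite, the lemma follows.
\end{proof}

\end{document}
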